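\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Al}{{\mathfrak A}}
\newcommand{\f}{{\mathbf f}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[A Cantor Set and a Half-Line]{Analytic Quasi-Periodic Schr\"odinger Operators Whose Spectrum Is the Union of a Cantor Set and a Half-Line}
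\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $d\ge2$ we construct real-analytic quasi-periodic potentials on $\R^d$, with Diophantine frequencies, whose spectrum is the disjoint union of a Cantor set of zero measure and a half-line. The spectrum is purely singular continuous on the Cantor set and purely absolutely continuous on the half-line. This answers a question of Damanik, Fillman, and Gorodetski. In dimension two, such potentials exist for almost every choice of the frequencies. The main tool is a realization theorem: up to an analytic change of the energy, every discrete analytic quasi-periodic Schr\"odinger operator with Diophantine frequency is exactly the negative part of a continuum one, whose positive part is equivalent to the free operator.
\end{abstract}

\maketitle

\section{Introduction}

We study the spectrum $\sigma(H_V)$ of
\[
H_V=-\Delta+V\quad\text{in }L^2(\R^d)
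\]
for bounded real potentials $V$. If $d\ge2$ and $V$ is periodic, then $\sigma(H_V)$ contains a half-line. This is the Bethe--Sommerfeld property; see \cite{P} and the references there. It persists for classes of limit-periodic and quasi-periodic potentials in the plane \cite{KL,KS}, and for quasi-periodic potentials with generic frequencies in all dimensions $d\geq 2$ \cite{KPS}. These results concern high energies. In the opposite direction, there are limit-periodic potentials on $\R^d$ whose entire spectrum is nowhere dense \cite{DFG19}. On the lattice $\Z^d$, quasi-periodic operators with Cantor spectrum were found by Helffer, Liu, Qu, and Zhou \cite{HLQZ}; see also \cite{KaPS}.

Damanik, Fillman, and Gorodetski \cite{DFG21} showed that one operator can display both features. They found potentials and energies $E_0<E_1$ such that the spectrum is a Cantor set below $E_0$ and contains $[E_1,\infty)$. Their potentials are piecewise constant and come from the Fibonacci sequence, a model studied further in \cite{DEFGM}. They are uniformly recurrent but not almost periodic. The spectrum between $E_0$ and $E_1$ and the spectral type on the half-line are not determined in \cite{DFG21}. Question~4 of that paper asks for an almost periodic example, and the authors point out that in the quasi-periodic class even a suitable one-dimensional building block was missing. To our knowledge the question has remained open.

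We answer it with analytic quasi-periodic potentials, for which we find the whole spectrum and its type. Write $\T=\R/\Z$, and for $\alpha\in\R^\nu$ let
\[
\beta(\alpha)=\limsup_{n\in\Z^\nu,\ |n|\to\infty}\frac1{|n|}\log\frac1{\operatorname{dist}(n\cdot\alpha,\Z)},\qquad |n|=\sum_j|n_j|.
\]
If $\alpha$ is Diophantine, that is, $\operatorname{dist}(n\cdot\alpha,\Z)\ge c|n|^{-C}$ for some $c,C>0$ and all $n\neq0$, then $\beta(\alpha)=0$.

\begin{definition}\label{d.qp}
Let $\omega_j=t_j(1,\alpha_j)$, $1\le j\le d$, with $t_j>0$ and $\alpha_j$ irrational. A \emph{separable analytic quasi-periodic family} with these frequencies is a family of potentials
\[
V_\vartheta(x)=\sum_{j=1}^dF_j(\vartheta_j+x_j\omega_j),\qquad\vartheta\in(\T^2)^d,
\]
where the $F_j:\T^2\to\R$ are real-analytic.
\end{definition}

\begin{theorem}\label{t.main}
For every $d\ge2$ there are a separable analytic quasi-periodic family with Diophantine $\alpha_1,\dots,\alpha_d$, a Cantor set $K$ of zero Lebesgue measure, and $E_1>\max K$ such that, for every $\vartheta$,
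\begin{enumerate}
\item[(i)] $\sigma(H_{V_\vartheta})=K\cup[E_1,\infty)$;
\item[(ii)] the spectrum is purely singular continuous on $K$ and purely absolutely continuous on $[E_1,\infty)$.
\end{enumerate}
\end{theorem}

There is considerable freedom in the frequencies. Let $q_n(\alpha)$ denote the continued fraction denominators of $\alpha$.

\begin{theorem}\label{t.freq}
Let $t_1,\dots,t_d>0$ be arbitrary. A family, a set $K$, and an energy $E_1$ with the spectral properties in Theorem~\ref{t.main} exist in each of the following cases.
\begin{enumerate}
\item[(a)] $d\ge2$ and $\alpha_1,\dots,\alpha_d\in\mathcal F_d$, where $\mathcal F_d\subset\R$ is a certain dense set of positive Hausdorff dimension.
\item[(b)] $d=2$, both $\beta(\alpha_1)$ and $\beta(\alpha_2)$ are finite, and
\begin{equation}\label{e.comp}
\liminf_{m,n\to\infty}|\log q_m(\alpha_1)-\log q_n(\alpha_2)|<\infty.
\end{equation}
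\end{enumerate}
Case {\rm(b)} includes every pair $(\alpha,\alpha)$ with $\beta(\alpha)<\infty$, and Lebesgue almost every pair $(\alpha_1,\alpha_2)$.
\end{theorem}

\begin{remark}
(a) Replacing $V(x)$ by $t^2V(tx)$ makes the potential as small as we like in $L^\infty$.

(b) Part (ii) also answers, for these potentials, the question about spectral measures in \cite[Question~5]{DFG21}.

(c) Our potentials are almost periodic in the sense of Bohr. They do not have the exact local repetitions that define uniform recurrence in \cite{DFG21}.
\end{remark}

As in \cite{DFG19,DFG21,HLQZ}, separability reduces the problem to one dimension, and the Cantor set is a sum of thin one-dimensional spectra. Our thin spectra come from the critical almost Mathieu operator. Criticality is destroyed by arbitrarily small perturbations, so an approximate tight-binding description of a continuum operator would not suffice. The new ingredient is an exact one, Theorem~\ref{t.real}. Given a discrete analytic quasi-periodic Schr\"odinger operator $J$ under a mild arithmetic condition, it produces an analytic quasi-periodic potential $V$ on $\R$ and an analytic monotone function $\E<0$ with
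\[
-\frac{d^2}{dx^2}+V\ \cong\ \E(J)\oplus\Big(-\frac{d^2}{dx^2}\Big),
\]
where $\cong$ denotes unitary equivalence.

We obtain $V$ by prescribing the analytic properties of its eigenfunctions. This is the classical Baker--Akhiezer method \cite{Kr,SW}, and $V$ is a generalized reflectionless potential in the spirit of Marchenko \cite{M}. What we add is a gluing condition built from the Floquet solutions of $J$, together with a change of spectral parameter under which translation by one unit becomes the shift of $J$. The closest earlier results known to us are the reduction of $\delta$-potentials to almost Mathieu equations with energy-dependent coupling \cite{BFLT}, and the embedding theorem of You and Zhou \cite{YZ} for a single cocycle close to a constant. We need a smooth potential that works for a whole interval of energies.

Section~\ref{s.abs} contains two abstract criteria for sums of spectra. In Section~\ref{s.back} we collect background, state the realization theorem, and deduce Theorems~\ref{t.main} and~\ref{t.freq}. The potential is constructed in Section~\ref{s.con}. Its spectrum is analyzed in Sections~\ref{s.hi} and~\ref{s.lo}, and Section~\ref{s.q} lists what remains open.

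\section{Abstract Criteria for Sums of Spectra}\label{s.abs}

From now on $H_0=-d^2/dx^2$ in $L^2(\R)$.

\begin{lemma}\label{l.sum}
Let $V(x)=\sum_{j=1}^d V_j(x_j)$. Suppose $H_{V_j}\cong B_j\oplus H_0$, where $B_j$ is bounded and self-adjoint, has no eigenvalues, and has nonempty spectrum $K_j\subset(-\infty,0)$. Suppose also that $K=K_1+\dots+K_d$ has zero Lebesgue measure and that
\begin{equation}\label{e.gap}
\sum_i\diam K_i<\min_j|\max K_j|.
\end{equation}
Then $K$ is a Cantor set, $E_1:=\min_j\sum_{i\ne j}\min K_i>\max K$, and $H_V$ satisfies {\rm(i)} and {\rm(ii)} of Theorem~\ref{t.main}.
\end{lemma}

\begin{proof}
In the tensor product, $H_V$ splits into $2^d$ summands, indexed by the set $S$ of coordinates in which the free part is chosen. The spectrum of a summand is the sum of the spectra of its factors. The spectral measure of a product vector is the convolution of the spectral measures of its factors, and product vectors are total.

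For $S=\emptyset$ the spectrum is $K$. The convolutions have no atoms and live on a null set, so they are singular continuous. The $K_j$ have no isolated points, since the $B_j$ have no eigenvalues. Hence $K$ is compact, perfect, and nowhere dense.

For $S\ne\emptyset$ one factor of each convolution is absolutely continuous, so the summand is purely absolutely continuous. Its spectrum is $[\sum_{i\notin S}\min K_i,\infty)$, and the union of these half-lines is $[E_1,\infty)$. Finally, \eqref{e.gap} gives $\max K=\sum_i\max K_i<\sum_{i\ne j}\min K_i$ for each $j$.
\end{proof}

The second criterion treats the borderline case of two sets of dimension $1/2$. It rests on the following version of Besicovitch's projection theorem, a special case of \cite[Theorem~1.2 and Definition~2.4]{HJJL}. That paper also applies it to a product of two such sets.

Let $\Lambda$ be a compact interval, let $P_\lambda(z)$ be a smooth real function on $\Lambda\times\R^2$, and put $T=(P_\lambda(z)-P_\lambda(z'))/|z-z'|$. Suppose that for each compact subset of $\R^2$ there is $c>0$ such that $|T|\le c$ implies $|\partial_\lambda T|\ge c$ for all $z\ne z'$ in that subset. If $X\subset\R^2$ is compact and purely $1$-unrectifiable with $\mathcal H^1(X)<\infty$, then $P_\lambda(X)$ is a null set for almost every $\lambda$.

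\begin{lemma}\label{l.proj}
Let $C_1,C_2$ be compact subsets of the interior of a compact interval $I$. Suppose there are $r_n\to0$ such that both sets can be covered by $O(r_n^{-1/2})$ intervals of length $r_n$. Let $g(z)$ and $g_\lambda(z)$ be smooth on $I$ and on $\Lambda\times I$, respectively, and assume that $g'$ and $\partial_\lambda\partial_zg_\lambda$ have no zeros. Then $g(C_1)+g_\lambda(C_2)$ is a null set for almost every $\lambda\in\Lambda$.
\end{lemma}

\begin{proof}
The set $X=C_1\times C_2$ is covered by $O(1/r_n)$ squares of side $r_n$, so $\mathcal H^1(X)<\infty$. Both $C_j$ are null sets. Hence any Lipschitz curve has derivative zero almost everywhere on the preimage of $X$, and $X$ is purely $1$-unrectifiable.

Choose a smooth $\chi:\R\to I$ with $\chi'>0$ that is the identity on $C_1\cup C_2$. Put $P_\lambda(z)=g(\chi(z_1))+g_\lambda(\chi(z_2))$. On a compact set there are $c,C>0$ with
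\[
|T|\ge\frac{c|z_1-z_1'|-C|z_2-z_2'|}{|z-z'|},\qquad|\partial_\lambda T|\ge\frac{c|z_2-z_2'|}{|z-z'|}.
\]
If $|T|\le c/2$, the first inequality gives $|z_2-z_2'|\ge c|z-z'|/(2c+2C)$. The second then bounds $|\partial_\lambda T|$ from below, and the projection theorem applies.
\end{proof}

\section{Background}\label{s.back}

\subsection{Discrete Quasi-Periodic Operators}

Let $v:\T^\nu\to\R$ be continuous, and let $\alpha\in\R^\nu$ be such that $1,\alpha_1,\dots,\alpha_\nu$ are rationally independent. On $\ell^2(\Z)$ consider
\[
(J_\theta u)(n)=u(n+1)+u(n-1)+v(\theta+n\alpha)u(n).
\]
Its spectrum does not depend on $\theta$. For $\nu=1$ and $v(\theta)=2\cos2\pi\theta$ this is the critical almost Mathieu operator, and we denote its spectrum by $\Sigma_\alpha\subset[-4,4]$. We use three known results.

\begin{theorem}\label{t.amo}
The critical almost Mathieu operator has the following properties.
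\begin{enumerate}
\item[(a)] {\rm(Jitomirskaya \cite{J21})} It has no eigenvalues, for any $\theta$ and any irrational $\alpha$.
\item[(b)] {\rm(Helffer--Liu--Qu--Zhou \cite[Theorem~1.3]{HLQZ})} For each $\delta\in(0,1)$ there is a dense set of irrational $\alpha$, of positive Hausdorff dimension, for which $\beta(\alpha)=0$ and $\Sigma_\alpha$ has upper box dimension at most $\delta$.
\item[(c)] {\rm(Becker--Jitomirskaya--Krasovsky \cite[Theorem~7.11]{BJK1}, \cite[Theorem~2.1]{BJK2})} For every irrational $\alpha$ and $n\ge4$, the set $\Sigma_\alpha$ can be covered by at most $q_n+q_{n-1}$ intervals of total length at most $C/q_n$, with an absolute constant $C$.
\end{enumerate}
\end{theorem}

\subsection{Weyl Matrices}\label{ss.weyl}

We recall some standard facts from \cite{T1,T2}. Let $V:\R\to\R$ be bounded and $E\notin\R$. Let $f_\pm$ be nonzero solutions of $-f''+Vf=Ef$ that are square integrable at $\pm\infty$, and put $\f_\pm=(f_\pm(0),f_\pm'(0))^T$. The Weyl matrix
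\begin{equation}\label{e.M}
M(E)=\frac{\f_+\f_-^T+\f_-\f_+^T}{2\det(\f_+,\f_-)}
\end{equation}
is a matrix Herglotz function. If $\varrho$ is its representing matrix measure, then $H_V$ is unitarily equivalent to multiplication by the variable in $L^2(\varrho)$.

Similarly, $J_\theta$ is equivalent to multiplication by the variable in $L^2(\mu)$, where $\mu$ is the $2\times2$ matrix spectral measure of the pair $\delta_0,\delta_1$. Let $z\notin\sigma(J_\theta)$, let $u_\pm$ be nonzero solutions of $J_\theta u=zu$ that are square summable at $\pm\infty$, and put $\uu_\pm=(u_\pm(0),u_\pm(1))^T$. The formula for the Green function gives
\begin{equation}\label{e.MJ}
\frac{\uu_+\uu_-^T+\uu_-\uu_+^T}{2\det(\uu_+,\uu_-)}=\int\frac{d\mu(t)}{z-t}+\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}

\subsection{The One-Dimensional Result}

Let $S_\rho=\{\theta\in\C^\nu/\Z^\nu:\max_j|\Im\theta_j|<\rho\}$.

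\begin{theorem}[Realization theorem]\label{t.real}
Suppose $v$ has a bounded holomorphic extension to $S_\rho$, where $2\pi\rho>\beta(\alpha)$. Let $I=[-\|v\|_\infty-3,\|v\|_\infty+3]$. For all sufficiently large real $k$ there are real-analytic functions $F_k:\T^{1+\nu}\to\R$ and $\E_k:I\to(-\infty,0)$ such that
\[
-\frac{d^2}{dx^2}+F_k(x,\theta+x\alpha)\ \cong\ \E_k(J_\theta)\oplus H_0\qquad\text{for every }\theta\in\T^\nu.
\]
The function $\E_k(z)$ is jointly real-analytic in $(k,z)$, and on $I$ it satisfies
\begin{equation}\label{e.E}
\E_k(z)=-k^2-4k^2e^{-k}z+O(k^3e^{-2k}),\qquad\partial_z\E_k<0,\qquad\partial_k\partial_z\E_k>0.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.freq}]
Apply Theorem~\ref{t.real} to $v=2\cos2\pi\theta$ and $\alpha=\alpha_j$, with a parameter $k_j\in[k,k+1]$. This is possible because $v$ is entire and $\beta(\alpha_j)<\infty$. Call the resulting functions $F^{(j)}_{k_j}$ and $\E^{(j)}_{k_j}$, and use $F_j=t_j^2F^{(j)}_{k_j}$ in Definition~\ref{d.qp}.

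After a dilation and a translation, the $j$-th one-dimensional operator is equivalent to $B_j\oplus H_0$, where $B_j=t_j^2\E^{(j)}_{k_j}(J_\theta)$ for some $\theta$. By Theorem~\ref{t.amo}(a), $B_j$ has no eigenvalues. Its spectrum $K_j=t_j^2\E^{(j)}_{k_j}(\Sigma_{\alpha_j})$ is independent of the phase. By \eqref{e.E}, condition \eqref{e.gap} holds once $k$ is large. In view of Lemma~\ref{l.sum}, it remains to choose the $k_j$ so that $K=\sum K_j$ is a null set.

\emph{Case} (a). Let $\mathcal F_d$ be the set in Theorem~\ref{t.amo}(b) with $\delta=1/(d+1)$, and take $k_j=k$. Then $K$ is a Lipschitz image of $\prod\Sigma_{\alpha_j}$, so its upper box dimension is at most $d/(d+1)$ and it is a null set. The Liouville numbers have Hausdorff dimension zero, so $\mathcal F_d$ contains Diophantine numbers. This also proves Theorem~\ref{t.main}.

\emph{Case} (b). By \eqref{e.comp} there are arbitrarily large $q=q_m(\alpha_1)$ and $q'=q_n(\alpha_2)$ whose ratio is bounded above and below. Subdividing the covers in Theorem~\ref{t.amo}(c), we cover both $\Sigma_{\alpha_1}$ and $\Sigma_{\alpha_2}$ by $O(q)$ intervals of length $q^{-2}$. Take $k_1=k$. By \eqref{e.E}, Lemma~\ref{l.proj} applies to $g=t_1^2\E_k^{(1)}$ and $g_\lambda=t_2^2\E_\lambda^{(2)}$. Hence $K$ is a null set for almost every $k_2\in[k,k+1]$.

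It remains to see that \eqref{e.comp} holds for almost every pair. Fix an irrational $\alpha_1$, a number $C>2$, and $Q=q_m(\alpha_1)>1$. If no denominator of $\alpha_2$ lies in $[Q,CQ]$, then $\operatorname{dist}(q\alpha_2,\Z)<1/(CQ)$ for some $1\le q<Q$. Such $\alpha_2\in[0,1]$ form a set of measure at most $2/C$. By Fatou's lemma, the same bound holds for the set of $\alpha_2$ for which this happens for all large $m$. Now let $C\to\infty$.
\end{proof}

\section{Construction of the Potential}\label{s.con}

We now prove Theorem~\ref{t.real}. Constants in $O(\cdot)$ depend only on $v$, $\alpha$, and $\rho$. The energy is written as $E=-\kappa^2$. The potential will be a chain of solitons $-2k^2\cosh^{-2}k(x-n)$, $n\in\Z$, with an exponentially small correction that encodes $v$.

\subsection{Floquet Solutions at Large Energies}

Put $R=2\sup_{S_\rho}|v|+4$, and fix $\rho'>0$ with $2\pi(\rho-\rho')>\beta(\alpha)$. The next lemma is the only step in the proof of Theorem~\ref{t.real} that uses the arithmetic of $\alpha$.

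\begin{lemma}\label{l.floq}
There are holomorphic functions $\gamma(z)=O(1/z)$ and $p_\pm(\theta,z)=1+O(1/z)$ on $S_{\rho'}\times\{|z|>R\}$, real for real arguments, such that, with $\zeta(z)=ze^{\gamma(z)}$, the sequences
\[
u_\pm(n;\theta,z)=\zeta(z)^{\mp n}p_\pm(\theta+n\alpha,z)
\]
solve the difference equation $J_\theta u=zu$. Their Wronskian $W=u_+(0)u_-(1)-u_+(1)u_-(0)$ satisfies $W=z(1+O(1/z))$ and $W(\theta+\alpha,z)=W(\theta,z)$.
\end{lemma}

\begin{proof}
The map $m\mapsto(z-v(\theta\pm\alpha)-m(\theta\pm\alpha,z))^{-1}$ is a contraction of the unit ball of the bounded holomorphic functions on $S_\rho\times\{|z|>R\}$. Let $m_\pm$ be its fixed point. Since $|v+m_\pm|\le|z|/2$, the function $\log(zm_\pm)$ is well defined, and it is $O(1/z)$. Let $-\gamma_\pm(z)$ be its mean over $\T^\nu$. Its Fourier coefficients are $O(e^{-2\pi\rho|n|}/|z|)$. By the choice of $\rho'$, the equation
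\[
\psi_\pm(\theta\pm\alpha,z)-\psi_\pm(\theta,z)=\log(zm_\pm(\theta,z))+\gamma_\pm(z)
\]
therefore has a holomorphic solution with mean zero that is $O(1/z)$ on $S_{\rho'}$.

Put $p_\pm=e^{\psi_\pm}$, $\zeta_\pm=ze^{\gamma_\pm}$, and $u_\pm(n)=\zeta_\pm^{\mp n}p_\pm(\theta+n\alpha)$. Then $u_\pm(n\pm1)=m_\pm(\theta+n\alpha)u_\pm(n)$, and the fixed point equation says that $J_\theta u_\pm=zu_\pm$. Clearly $W=z(1+O(1/z))$. Constancy of the Wronskian in $n$ gives $W(\theta)=e^{\gamma_--\gamma_+}W(\theta+\alpha)$. Averaging $\log(W/z)$ over $\theta$ for large $z$ shows that $\gamma_+=\gamma_-=:\gamma$. Every step commutes with complex conjugation.
\end{proof}

\subsection{The Change of Spectral Parameter}

Let $k$ be large, and set $w=\kappa-k$, $\eps=ke^{-k}$, and
\[
D=\{|w|<\tfrac34\},\qquad A=\{\tfrac14<|w|<\tfrac34\},\qquad\Omega=\{\kappa:|\kappa-k|>\tfrac14,\ |\kappa+k|>\tfrac14\}.
\]
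Let $\Al$ be the Banach algebra of Laurent series $f=\sum f_jw^j$ with norm
\[
\|f\|=\sum_{j\ge0}|f_j|(3/4)^j+\sum_{j<0}|f_j|(1/4)^j.
\]
Let $P_+$ and $P_-$ be the projections onto the powers $j\ge0$ and $j<0$, with ranges $\Al_\pm$, and write $[f]_0=f_0$. For any function put $f^*(\kappa)=f(-\kappa)$. If $f\in\Al_-$, then $f^*=\sum f_j(-2k-w)^j$ lies in $\Al_+$ and $\|f^*\|\le\|f\|$.

We repeatedly use the following observation. Suppose $g$ is holomorphic and $O(1/z)$ for $|z|>R$, and $\|1/\varphi\|=O(\eps)$. Expanding $g$ in powers of $1/z$ shows that $g\circ\varphi\in\Al$ and $\|g\circ\varphi\|=O(\eps)$.

\begin{lemma}\label{l.phi}
For large $k$ there are holomorphic functions $\varphi$ on $D$ and $h$ on $\Omega$, both commuting with complex conjugation, with the following properties.
\begin{enumerate}
\item[(a)] $\varphi=e^\kappa\frac{\kappa-k}{\kappa+k}e^{\xi}$ with $\xi\in\Al_+$ and $\|\xi\|=O(\eps)$. Moreover, $\|1/\varphi\|=O(\eps)$.
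\item[(b)] $hh^*=1$, $h=1+h_1/\kappa+O(\kappa^{-2})$ at infinity for some constant $h_1$, and
\begin{equation}\label{e.match}
\zeta\circ\varphi=e^\kappa/h\quad\text{on }A.
\end{equation}
\item[(c)] For $|z|<2R$, the function $\varphi-z$ has exactly one zero $s(z)$ in $D$, and this zero is simple. The function $\E_k=-s^2$ is real on $I$, is jointly analytic in $(k,z)$, and satisfies \eqref{e.E}.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi$ in the unit ball of $\Al_+$, define $\varphi_\xi$ by the formula in (a). Then
\[
1/\varphi_\xi=e^{-k}(2k+w)w^{-1}e^{-w-\xi}
\]
has norm $O(\eps)$. Writing $\gamma=\sum_{j\ge1}\gamma_jz^{-j}$, we get $\gamma\circ\varphi_\xi=\sum\gamma_j\varphi_0^{-j}e^{-j\xi}$. Both the norm of this element and its Lipschitz constant in $\xi$ are $O(\eps)$. Hence
\[
\xi\mapsto-P_+(\gamma\circ\varphi_\xi)-\big(P_-(\gamma\circ\varphi_\xi)\big)^*
\]
is a contraction. Its fixed point $\xi$ has norm $O(\eps)$ and real coefficients. Put
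\[
\varphi=\varphi_\xi,\qquad\eta=P_-(\gamma\circ\varphi),\qquad h=\frac{\kappa+k}{\kappa-k}\,e^{\eta^*-\eta}.
\]
Then $\xi+\gamma\circ\varphi=\eta-\eta^*$ on $A$, which is \eqref{e.match}. The other claims in (b) are immediate.

On $A$ we have $|\varphi|>2R$, and the only zero of $\varphi$ in $D$ is the simple one at $k$. Rouch\'e's theorem gives the zero $s(z)$, which is holomorphic in $z$ and real for real $z$. On $D$ we have $|\varphi|\ge c|w|/\eps$ and $\varphi=\frac{w}{2\eps}(1+O(|w|+\eps))$. Thus $s(z)=k+2\eps z+O(\eps^2)$, which gives the expansion in \eqref{e.E} for $|z|<2R$.

In the variable $w$, the construction of $\xi$ and $s$ and these estimates remain valid for complex $k$ with $\Re k$ large and $|\Im k|<1$. The result is holomorphic in $k$. By Cauchy's estimates we may differentiate the expansion on $I$:
\[
\partial_z\E_k=-4k^2e^{-k}+O(k^3e^{-2k}),\qquad\partial_k\partial_z\E_k=4k(k-2)e^{-k}+O(k^3e^{-2k}).\qedhere
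\]
\end{proof}

From now on $u_\pm(n)$, $W$, and $\zeta$ are evaluated at $z=\varphi(\kappa)$, so they are functions on $A$. Uniformly for $\theta\in S_{\rho'}$,
\begin{equation}\label{e.uest}
u_\pm(n)=\varphi^{\mp n}(1+O(\eps))\quad(|n|\le1),\qquad W=\varphi\,(1+O(\eps)).
\end{equation}
Here the error terms are measured in $\Al$, and they are holomorphic in $\theta$.

\subsection{The Gluing Problem}

\begin{definition}
Let $x\in\C$ and $\theta\in S_{\rho'}$. For $G$ holomorphic on $\Omega$, put
\[
f_+=e^{-\kappa x}G,\qquad f_-=-e^{\kappa x}G^*,\qquad c_n=\frac{f_+u_-(n)-f_-u_+(n)}{W}\quad\text{on }A.
\]
We call $G$ \emph{admissible at} $(x,\theta)$ if every $c_n$ extends holomorphically to $D$.
\end{definition}

Admissible functions form a vector space. We record four properties.

\smallskip
\noindent(A1) We have $c_{n+1}+c_{n-1}=(\varphi-v(\theta+n\alpha))c_n$, so it suffices that $c_0$ and $c_1$ extend. Also $f_\pm=c_1u_\pm(0)-c_0u_\pm(1)$ on $A$.

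\smallskip
\noindent(A2) Multiplying $G$ by an even function of $\kappa$ multiplies each $c_n$ by that function.

\smallskip
\noindent(A3) $G$ is admissible at $(x,\theta+\alpha)$ if and only if $hG$ is admissible at $(x+1,\theta)$. Indeed, by Lemma~\ref{l.phi}(b), replacing $(G,x)$ by $(hG,x+1)$ multiplies $f_\pm$ by $\zeta^{\mp1}$ on $A$. Moreover, $u_\pm(n;\theta+\alpha)=\zeta^{\pm1}u_\pm(n+1;\theta)$. So $c_{n+1}$ for $(hG,x+1,\theta)$ equals $c_n$ for $(G,x,\theta+\alpha)$.

\smallskip
\noindent(A4) If $G(x,\kappa)$ is holomorphic and is admissible at $(x,\theta)$ for all $x$ in an open set, then so is $(\partial_x-\kappa)G$. Indeed, this operation replaces $f_\pm$ and $c_n$ by their $x$-derivatives, and the negative Laurent coefficients of $c_n$ vanish identically in $x$.

\begin{prop}\label{p.solve}
Let $k$ be large, $|\Im x|<1/k$, and $\theta\in S_{\rho'}$.
\begin{enumerate}
\item[(a)] An admissible function that is bounded at infinity vanishes identically.
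\item[(b)] There is exactly one admissible function of the form
\[
G(x,\kappa;\theta)=\kappa+b(x,\theta)+O(1/\kappa),\qquad\kappa\to\infty.
\]
It is holomorphic in all variables, real for real arguments, and satisfies
\begin{equation}\label{e.cov}
G(x+1,\kappa;\theta)=h(\kappa)\,G(x,\kappa;\theta+\alpha).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $|\Re x|<2/3$. By Liouville's theorem, a holomorphic function on $\Omega$ with $G=\tau\kappa+O(1)$ at infinity has the form
\[
G=\tau\kappa+b+y_1+y_2^*,\qquad y_1=P_-G,\quad y_2=P_-G^*,
\]
with $b\in\C$. We fix $\tau\in\{0,1\}$ and look for $(y_1,y_2,b)\in\Al_-\times\Al_-\times\C$.

We claim that admissibility is equivalent to the three equations
\begin{equation}\label{e.three}
P_-(e^{\kappa x}c_1)=0,\qquad P_-(e^{-\kappa x}c_{-1})=0,\qquad[\varphi c_0]_0=0.
\end{equation}
The first two say that $c_{\pm1}$ extend to $D$. If they do, then $c_0=(c_1+c_{-1})/(\varphi-v(\theta))$ has at most one pole in $D$, and it is simple, by Lemma~\ref{l.phi}(c). The function $\varphi/w$ is holomorphic and has no zeros in $D$. So the pole is absent exactly when $\oint_{|w|=1/2}c_0\varphi\,dw/w=0$, which is the third equation. This proves the claim.

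By \eqref{e.uest},
\begin{align*}
e^{\kappa x}c_1&=(1+O(\eps))G+e^{2\kappa x}O(\eps^2)G^*,\\
e^{-\kappa x}c_{-1}&=(1+O(\eps))G^*+e^{-2\kappa x}O(\eps^2)G,\\
\varphi c_0&=(1+O(\eps))e^{-\kappa x}G+(1+O(\eps))e^{\kappa x}G^*.
\end{align*}
Put $\delta=k^2e^{-2k/3}$. Then $\eps\le\delta$ and $\|e^{\pm2\kappa x}\|\,\eps^2=O(\delta)$. Since $|\Im kx|<1$, we also have $|e^{\pm kx}|=O(|\cosh kx|)$. Next,
\begin{align*}
[e^{-\kappa x}G]_0&=e^{-kx}\big(b+\tau k+[e^{-wx}(y_1+y_2^*)]_0\big),\\
[e^{\kappa x}G^*]_0&=e^{kx}\big(b-\tau k+[e^{wx}(y_1^*+y_2)]_0\big).
\end{align*}
After the third equation is divided by $2\cosh kx$, the system \eqref{e.three} therefore reads
\begin{equation}\label{e.system}
y_1=Q_1,\qquad y_2=Q_2,\qquad b+\ell(y_1,y_2)=\tau k\tanh kx+Q_3.
\end{equation}
Here $\ell$ is a linear functional of norm $O(1)$. The $Q_i$ are linear in $(\tau,y_1,y_2,b)$ and have size
\[
O(\delta)\big(\|G\|+\|G^*\|\big)=O(\delta)\big(\tau k+|b|+\|y_1\|+\|y_2\|\big).
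\]
The left side of \eqref{e.system} is a triangular operator whose inverse has norm $O(1)$. For large $k$, a Neumann series gives a unique solution. It is holomorphic in $(x,\theta)$, it vanishes if $\tau=0$, and for $\tau=1$ it satisfies
\begin{equation}\label{e.b}
b=k\tanh kx+O(k\delta).
\end{equation}

The same estimates hold for the weaker algebra norm $\sum|f_j|2^{-j}$, which is finite for every function holomorphic on $A$. So uniqueness holds among all holomorphic $G$ with the stated growth. This proves (a), and the existence and uniqueness in (b), for $|\Re x|<2/3$.

Since $h(\infty)=1$, property (A3) extends these statements to all $\Re x$ and gives \eqref{e.cov}. For real $x$ and $\theta$, the function $\overline{G(\bar\kappa)}$ is also admissible, so it equals $G$.
\end{proof}

\subsection{The Potential}

Define $V(x,\theta)=-2\partial_xb(x,\theta)$. By (A4), the function
\[
(\partial_x-\kappa)^2G-(\kappa^2+V)G=\partial_x^2G-2\kappa\,\partial_xG-VG
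\]
is admissible. At infinity it equals $-(2\partial_xb+V)\kappa+O(1)=O(1)$, so it vanishes by Proposition~\ref{p.solve}(a). Thus, for $\kappa\in\Omega$, both $f_+$ and $f_-$ solve
\begin{equation}\label{e.ode}
-f''+V(x,\theta)f=-\kappa^2f.
\end{equation}

By \eqref{e.cov}, $b(x+1,\theta)=b(x,\theta+\alpha)+h_1$, and so $V(x+1,\theta)=V(x,\theta+\alpha)$. It follows that
\[
F_k(x,\theta):=V(x,\theta-x\alpha)
\]
is a real-analytic real function on $\T^{1+\nu}$, with $V(x,\theta)=F_k(x,\theta+x\alpha)$. By \eqref{e.b} and Cauchy's estimate, $F_k=-2k^2\cosh^{-2}kx+O(k^4e^{-2k/3})$ for $|x|\le1/2$.

\subsection{Wronskians and the Weyl Matrix}

For the rest of the proof, fix $\theta\in\T^\nu$ and let $H=-d^2/dx^2+V(x,\theta)$. Let $G_0$ and $G_1$ be the values of $G$ and $(\partial_x-\kappa)G$ at $x=0$. Both are admissible at $(0,\theta)$, and $G_0\sim\kappa$, $G_1\sim-\kappa^2$ at infinity. The Cauchy data of $f_\pm$ at $x=0$ are
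\[
\f_+=(G_0,G_1)^T,\qquad\f_-=-\f_+^*.
\]
Their Wronskian $\W=\det(\f_+,\f_-)$ is an odd holomorphic function on $\Omega$. Let $Y$ be the matrix whose rows are the pairs $(c_1,-c_0)$ belonging to $G_0$ and to $G_1$. It is holomorphic on $D$ and real on the real axis. By (A1),
\begin{equation}\label{e.Y}
\f_\pm=Y\uu_\pm,\qquad\W=W\det Y\qquad\text{on }A.
\end{equation}

\begin{lemma}\label{l.wr}
The function $\det Y$ has no zeros in $D$. The only zero of $\W$ in $\Omega$ is a simple zero at $\kappa=0$.
\end{lemma}

\begin{proof}
Let $a\ne0$ be a row vector and $\kappa_0\in\C$. The function $\widetilde G=a\f_+/(\kappa^2-\kappa_0^2)$ is bounded at infinity and does not vanish identically. By Proposition~\ref{p.solve}(a), it cannot be both holomorphic on $\Omega$ and admissible. We show that each forbidden zero would produce such a function.

Suppose $\det Y(\kappa_0)=0$ with $\kappa_0\in D$, and choose $a$ with $aY(\kappa_0)=0$. If $\kappa_0\notin A$, then $\pm\kappa_0\notin\Omega$. If $\kappa_0\in A$, then $a\f_+(\pm\kappa_0)=0$ by \eqref{e.Y}. In both cases $\widetilde G$ is holomorphic on $\Omega$. By (A2), its pair $(c_1,-c_0)$ is $aY/(\kappa^2-\kappa_0^2)$, which is holomorphic on $D$. This is a contradiction. By \eqref{e.Y} and oddness, $\W$ therefore has no zeros in $A\cup(-A)$.

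Suppose $\W(\kappa_0)=0$ with $\kappa_0\ne0$ and $\pm\kappa_0\notin D$. Choose $a$ with $a\f_+(\pm\kappa_0)=0$. Then $\widetilde G$ is holomorphic on $\Omega$ and admissible, again a contradiction.

Finally, $\W'(0)=2\det(\f_+(0),\partial_\kappa\f_+(0))$. If this vanishes, choose $a$ so that $a\f_+$ vanishes to second order at $0$, and take $\kappa_0=0$.
\end{proof}

By \eqref{e.cov}, $f_\pm(x+n,\kappa;\theta)=(e^{-\kappa}h)^{\pm n}f_\pm(x,\kappa;\theta+n\alpha)$. For large $\Re\kappa$ we have $|e^{-\kappa}h|<1$, so $f_\pm$ decays exponentially at $\pm\infty$. Hence the Weyl matrix of $H$ is
\begin{equation}\label{e.Mk}
M(-\kappa^2)=\frac{\f_+\f_-^T+\f_-\f_+^T}{2\W}
\end{equation}
for nonreal $\kappa$ with large real part. The intersection of $\Omega$ with each open quadrant is connected. By Lemma~\ref{l.wr} and the identity theorem, \eqref{e.Mk} holds for all nonreal $\kappa\in\Omega$ with $\Re\kappa>0$. Let $\varrho$ be the measure of $M$.

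\section{The High-Energy Regime}\label{s.hi}

\begin{prop}\label{p.hi}
The part of $H$ in its spectral subspace for $[0,\infty)$ is unitarily equivalent to $H_0$.
\end{prop}

\begin{proof}
Positive energies correspond to nonzero imaginary $\kappa$. By \eqref{e.Mk} and Lemma~\ref{l.wr}, $M$ extends continuously from the upper half-plane to $(0,\infty)$. Thus $\varrho$ is absolutely continuous there, with density $\pi^{-1}\Im M(E+i0)$.

For such $\kappa$ we have $\f_-=-\overline{\f_+}$. Hence $\W$ is purely imaginary and $M=-\Re(\f_+\overline{\f_+}^{\,T})/\W$. Since $\W\ne0$, the vectors $\f_+$ and $\overline{\f_+}$ are independent, so $\Re(\f_+\overline{\f_+}^{\,T})$ is positive definite. The density therefore has rank two at every $E>0$.

Near $E=0$, Lemma~\ref{l.wr} gives $M(E)=O(|E|^{-1/2})$, so $\varrho(\{0\})=0$. Thus the part of $H$ in question has Lebesgue spectrum of multiplicity two on $[0,\infty)$, as does $H_0$.
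\end{proof}

\section{The Low-Energy Regime}\label{s.lo}

\begin{prop}\label{p.lo}
The part of $H$ in its spectral subspace for $(-\infty,0)$ is unitarily equivalent to $\E_k(J_\theta)$.
\end{prop}

\begin{proof}
Negative energies correspond to $\kappa>0$. By \eqref{e.Mk} and Lemma~\ref{l.wr}, $M$ continues holomorphically across the points with $|\kappa-k|>1/4$, so $\varrho$ has no mass there. It remains to consider $\kappa\in D$.

On $A$ we have $|\zeta|>1$, so $u_\pm$ is square summable at $\pm\infty$. Inserting \eqref{e.Y} into \eqref{e.Mk} and using \eqref{e.MJ}, we obtain
\begin{equation}\label{e.MY}
M(-\kappa^2)=\frac1{\det Y}\,Y\left(\int\frac{d\mu(t)}{\varphi(\kappa)-t}+\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}\right)Y^T
\end{equation}
for nonreal $\kappa\in A$. By Lemmas~\ref{l.phi}(c) and~\ref{l.wr}, the right side is holomorphic on $D$ outside the real set $s(\sigma(J_\theta))$. Hence \eqref{e.MY} holds on all of $D\setminus\R$.

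For $t\in\sigma(J_\theta)$, put $Y_t=Y(s(t))$ and $r(t)=2s(t)s'(t)/\det Y_t\in\R\setminus\{0\}$. For any constant matrix $N$, the two functions
\[
\frac{Y(\kappa)NY(\kappa)^T}{\det Y(\kappa)\,(\varphi(\kappa)-t)}\qquad\text{and}\qquad\frac{r(t)\,Y_tNY_t^T}{\kappa^2-s(t)^2}
\]
have the same principal part at $\kappa=s(t)$ and no other pole in $D$. Their difference is holomorphic in $\kappa\in D$. By Cauchy's formula, it is locally bounded uniformly in $t$. Since $\kappa^2-s(t)^2=\E_k(t)-E$, it follows that
\[
M(E)-\int\frac{r(t)\,Y_t\,d\mu(t)\,Y_t^T}{\E_k(t)-E}
\]
extends holomorphically to $\{-\kappa^2:\kappa\in D\}$.

By Stieltjes inversion, the restriction of $\varrho$ to $(-\infty,0)$ is the image of $r(t)Y_t\,d\mu(t)\,Y_t^T$ under the injective map $\E_k$. The function $r$ has constant sign, since the same formula defines it continuously and without zeros on $I$. It is positive because $\varrho\ge0$. Each $Y_t$ is real and invertible, so
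\[
g\mapsto\sqrt{r(t)}\;Y_t^T\,g(\E_k(t))
\]
is a unitary map from $L^2((-\infty,0),\varrho)$ onto $L^2(\mu)$. It carries multiplication by $E$ to multiplication by $\E_k(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.real}]
Take $F_k$ from Section~\ref{s.con} and $\E_k$ from Lemma~\ref{l.phi}(c), and combine Propositions~\ref{p.hi} and~\ref{p.lo}.
\end{proof}

\section{Discussion, Questions, and Outlook}\label{s.q}

The gap between $K$ and the half-line can be closed. In case (a) of Theorem~\ref{t.freq}, the set $K$ is a null Cantor set for every choice of the $t_j$. Keep the other parameters fixed and let $t_d\to0$. Then $E_1-\max K$ varies continuously and tends to $-\sum_{j<d}\diam K_j<0$. So for some $t_d$, the Cantor set ends exactly where the half-line begins.

Theorem~\ref{t.real} also transfers other discrete phenomena to the continuum. For example, take $v=2\lambda\cos2\pi\theta$ with $\lambda>1$ and $\alpha$ Diophantine. Then $J_\theta$ has pure point spectrum for almost every $\theta$ \cite{J99}. The decomposition in the proof of Lemma~\ref{l.sum} yields analytic quasi-periodic operators in $L^2(\R^d)$ that, for almost every phase, are pure point below an energy $E_1$ and purely absolutely continuous above it.

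We have not been able to settle the following questions.

\begin{quest}
For $d\ge3$, do potentials as in Theorem~\ref{t.main} exist for almost every choice of the frequencies?
\end{quest}

Our argument needs the dimensions of the one-dimensional spectra to add up to at most one. For almost every $\alpha$, the Hausdorff dimension of $\Sigma_\alpha$ is bounded below by a positive absolute constant \cite{QW}. So for large $d$ the argument would need a different discrete model. Some models have thinner spectra \cite{BJK2}, but their hopping terms have zeros, and Theorem~\ref{t.real} does not cover them.

\begin{quest}
Can the potential in Theorem~\ref{t.main} be a trigonometric polynomial?
\end{quest}

Our sampling functions are determined by the gluing problem, and we have no way to truncate their Fourier series while keeping the operator critical.

\begin{quest}
Is there a version of Theorem~\ref{t.real} for $\beta(\alpha)=\infty$?
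\end{quest}

In that case the cohomological equation in Lemma~\ref{l.floq} need not have a continuous solution, and (A3) depends on it.

\end{document}
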